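\documentclass[11pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{fullpage}
\usepackage{amssymb,amsmath}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bdry}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\St}{\operatorname{St}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{claim}{Claim}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\title{The complex of free factor systems of a free group}
\author{Claude}
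\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for $1\le k\le n$ the poset of proper systems of at most $k$ free factors in a free group of rank $n$ is homotopy equivalent to a wedge of spheres of dimension $n+k-3$, whether or not the factors are taken up to conjugacy. The case $k=1$ contains the theorem of Hatcher and Vogtmann, and the case $k=n$ determines the homotopy type of the simplicial boundary of Outer space. We also show that the Steinberg module is not the dualizing module of $\Aut(F_n)$ for any $n\ge2$.
\end{abstract}

\maketitle

\section{Introduction}

The non-trivial proper free factors of the free group $F_n$, ordered by inclusion, form a poset $FC_n$ which does for $\Aut(F_n)$ some of what the Tits building does for $GL(n,\Z)$. Hatcher and Vogtmann \cite{HV} found its homotopy type:

\begin{theorem*}[Hatcher--Vogtmann]
$FC_n$ is homotopy equivalent to a bouquet of $(n-2)$-spheres.
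\end{theorem*}

When a marked graph degenerates, several disjoint subgraphs can shrink at once, so near the boundary of Outer space one meets several free factors at a time. A {\it partial decomposition} of $F_n$ is a non-empty set $\{A_1,\dots,A_j\}$ of non-trivial proper subgroups such that $F_n=A_1*\cdots*A_j*B$ for some $B$, possibly trivial. These form a poset $PD_n$, in which $x\le y$ if each factor of $x$ lies in a factor of $y$. Replacing each $A_i$ by its conjugacy class gives the poset $FF_n$ of proper {\it free factor systems} of Handel and Mosher \cite{HM}. Let $PD_n^k$ and $FF_n^k$ be the subposets of elements with at most $k$ factors. Thus $PD_n^1=FC_n$, while $PD_n^n=PD_n$ and $FF_n^n=FF_n$. Our main theorem covers the whole range.

\begin{theorem}\label{main}
Let $n\ge2$ and $1\le k\le n$. Each of $PD_n^k$ and $FF_n^k$ has the homotopy type of a non-trivial bouquet of spheres of dimension $n+k-3$.
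\end{theorem}

Besides $PD_n^1$, two cases were known to be bouquets of spheres: $FF_n^1$, by Br\"uck and Gupta \cite{BG}, and $PD_n^n$, by Br\"uck, Miller and Piterman \cite{BMP}. We use the second of these in treating $PD_n^k$. The central new case is $FF_n^n$. Br\"uck and Gupta showed that $FF_n$ is homotopy equivalent to the simplicial boundary of (unreduced) Outer space, proved that it is $(n-2)$-connected, and asked for its homotopy type \cite[Question 1.1]{BG}. It was suggested in \cite{BMP} that $FF_n$ should be $(2n-4)$-connected. Evidence for this comes from work of Br\"uck and Piterman \cite{BP}, from an analogous theorem of Petersen and Wade for handlebodies \cite{PW}, and from Br\"uck's recent reduction of the problem to $3$-connected graphs \cite{Br}. Theorem~\ref{main} confirms it.

The proof for $FF_n$ applies to free products as well. Let $G=A_1*\cdots*A_m*F_N$ be a finitely generated group, with each $A_i$ non-trivial, and let $\cA=\{[A_1],\dots,[A_m]\}$. Write $FF(G,\cA)$ for the poset of free factor systems of $G$ strictly between $\cA$ and $\{[G]\}$.

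\begin{theorem}\label{CM}
If $2N+m\ge3$, then $FF(G,\cA)$ is Cohen--Macaulay of dimension $2N+m-3$. In particular, for $n\geq 2$ the simplicial boundary of Outer space in rank $n$ has the homotopy type of a bouquet of $(2n-3)$-spheres.
\end{theorem}

Hatcher and Vogtmann asked whether the {\it Steinberg module} $\St_n=\widetilde H_{n-2}(FC_n)$ is the dualizing module of $\Aut(F_n)$. Himes, Miller, Nariman and Putman \cite{HMNP} proved that $H_i(\Aut(F_n);\St_n\otimes\Q)=0$ for $i=0,1$. They deduced that the answer is no for $n=5$, and conjectured that it is always no, except possibly in low ranks. The complexes used here settle this too.

\begin{theorem}\label{steinberg}
Let $n\ge2$. Over any torsion-free subgroup of finite index in $\Aut(F_n)$, the module $\St_n$ has a finite free resolution of length $n-1$, and it is not the dualizing module. Moreover $H_i(\Aut(F_n);\St_n\otimes\Q)=0$ for all $i$.
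\end{theorem}

To study $FF_n$ we model it by the subcomplex at infinity in a contractible complex of graphs, and restore the missing graphs in stages. Adding a basepoint does not change the homotopy type, and neither does restoring the graphs which the basepoint disconnects. In any other graph, deleting the basepoint leaves a connected graph of smaller rank with several marked points. Each unit of rank lost costs two degrees of connectivity, but it brings an extra marked point and an extra edge at the basepoint, and these return one degree each. This allows an induction on the rank. The plan was suggested by the use of internally connected graphs in Willwacher's proof that the commutative graph complex has no cohomology in negative degrees \cite{Wil}.

\section{Free splittings}

We do not distinguish a poset from its geometric realization. A complex is {\it $q$-spherical} if it is $q$-dimensional and $(q-1)$-connected. Let $\kappa(X)$ be the largest $q\le\infty$ such that $X$ is $(q-2)$-connected. Then
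$$\kappa(\emptyset)=0,\qquad \kappa(S^{q-1})=q,\qquad \kappa(X*Y)\ge\kappa(X)+\kappa(Y).$$

\begin{lemma}\label{glue}
Suppose $X'$ is obtained from a complex $X$ in finitely many rounds, each of which attaches a family of contractible complexes $J$ along subcomplexes $E\subset J$ with $\kappa(E)\ge q$. Then $\kappa(X)\ge q$ if and only if $\kappa(X')\ge q$. If $q=\infty$, then $X\to X'$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
Each pair $(J,E)$ is $(q-1)$-connected, so up to homotopy only cells of dimension at least $q$ are attached.
\end{proof}

If $U_i$ is a subcomplex of a contractible complex $K_i$ for $1\le i\le c$, then
\begin{equation}\label{join}
\bigcup_{i=1}^c K_1*\cdots*K_{i-1}*U_i*K_{i+1}*\cdots*K_c\ \simeq\ S^{c-2}*U_1*\cdots*U_c,
\end{equation}
as one sees by replacing $K_i$ with the cone on $U_i$.

We use three standard facts about posets. A poset map $f\colon P\to P$ with $f(x)\le x$ for all $x$, or with $f(x)\ge x$ for all $x$, is a homotopy equivalence onto its image. Quillen's fiber lemma says that an order-preserving or order-reversing map $f\colon P\to Q$ is a homotopy equivalence if all the fibers $f^{-1}(Q_{\ge y})$ are contractible \cite{Qui}. Finally, given $c$ posets with distinct least and greatest elements and with proper parts $P_1,\dots,P_c$, the proper part of their product is homotopy equivalent to $S^{c-2}*P_1*\cdots*P_c$ \cite{Wal}.

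A {\it free factor system} of a finitely generated group $G$ is a set $\cA=\{[A_1],\dots,[A_m]\}$ of conjugacy classes of non-trivial subgroups with $G=A_1*\cdots*A_m*F_N$. We allow $m=0$ and $N=0$. Define the {\it complexity} to be
$$d=d(G,\cA)=2N+m.$$
Write $\cA\le\cB=\{[B_1],\dots,[B_j]\}$ if each $A_i$ is conjugate into some $B_l$. In this case the Kurosh subgroup theorem shows that the conjugates of the $A_i$ lying in $B_l$ form a free factor system $\cA|B_l$ of $B_l$, and that
\begin{equation}\label{interval}
[\cA,\cB]\cong\prod_l\bigl[\cA|B_l,\{[B_l]\}\bigr],\qquad
d(G,\cA)-d(G,\cB)=\sum_l\bigl(d(B_l,\cA|B_l)-1\bigr).
\end{equation}
Each term of the sum is non-negative, and it is zero only if $[B_l]\in\cA$. So complexity strictly decreases along chains, and for $d\ge2$ the poset $FF(G,\cA)$ has dimension at most $d-3$. This dimension is attained by adding $N$ cyclic factors one at a time and then merging factors two at a time.

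Let $X_s$ be the free $G$-set $G\times\{1,\dots,s\}$, whose elements we call {\it marks}. We always assume that $s\ge3$ if $N+m=0$, and that $s\ge1$ if $N+m=1$.

\begin{definition}
An $s$-marked {\it splitting} of $(G,\cA)$ is a simplicial tree $T$ with a cocompact $G$-action without inversions, together with an equivariant map from $X_s$ to the vertices of $T$, such that
\begin{enumerate}
\item edge stabilizers are trivial and each $A_i$ fixes a vertex;
\item at each vertex with trivial stabilizer, the valence plus the number of marks is at least $3$.
\end{enumerate}
Splittings are taken up to equivariant isomorphism respecting marks. The {\it trivial} splitting is a point.
\end{definition}

The non-trivial splittings are the simplices of a finite-dimensional simplicial complex $\cS_s=\cS_s(G,\cA)$. The vertices of the simplex $T$ correspond to the edges of the graph $T/G$, and its faces are obtained by collapsing edges. We regard the trivial splitting as the empty simplex. For $m=0$ this is Hatcher's complex of sphere systems in a connected sum of $N$ copies of $S^1\times S^2$ with $s$ punctures \cite{Hat}. When $m+s>0$, distinct oriented edges of $T$ cut off distinct subsets of $X_s\sqcup\bigsqcup_iG/A_i$, and $T$ is recovered from the nesting of these subsets. So in all cases a splitting is determined by its one-edge collapses and has no non-trivial automorphisms.

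Let $v$ be a vertex of $T/G$. Its group $G_v$ inherits a free factor system $\cA_v$, with invariants $N_v,m_v,d_v$, and
\begin{equation}\label{count}
N=b_1(T/G)+\sum_vN_v,\qquad m=\sum_vm_v.
\end{equation}
The edges and marks at a lift of $v$ form a free $G_v$-set, say with $s_v$ orbits. A refinement of $T$ is the same as a blow-up of each $v$ to an $s_v$-marked splitting of $(G_v,\cA_v)$. Hence the link of $T$ is the join of the complexes $\cS(v)=\cS_{s_v}(G_v,\cA_v)$.

We call $T$ {\it simple} if each non-trivial vertex stabilizer is conjugate to some $A_i$. By \eqref{count}, this means that $b_1(T/G)=N$ and the $A_i$ fix vertices in distinct orbits. A refinement is simple if and only if the splittings inserted at all the vertices are simple. Collapsing an edge of a simple splitting gives a simple splitting unless the edge is a loop of $T/G$ or joins two vertices with non-trivial groups.

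Let $\cO_s$ be the poset of simple splittings. If $d\le1$, then all splittings are simple, and $\cO_s$ has the trivial splitting as least element. If $d\ge2$, the trivial splitting is not simple, and we write $\bdry\cS_s$ for the subcomplex of non-simple splittings. For $(F_n,\emptyset)$, the complexes $\bdry\cS_0$ and $\bdry\cS_1$ are the simplicial boundaries of Outer space and Autre space. The poset $\cO_0$ is the spine of relative Outer space, and our starting point is the following.

\begin{theorem*}[Culler--Vogtmann \cite{CV}, Guirardel--Levitt \cite{GL}]
If $N+m\ge2$, then $\cO_0$ is contractible.
\end{theorem*}

The next lemma adapts the treatment of punctures in \cite{Hat} and \cite{HV}. In it, $X_s$ is regarded as a discrete space.

\begin{lemma}\label{marks}
$\cS_{s+1}\simeq\cS_s*X_s$. If $d\ge2$, then also $\bdry\cS_{s+1}\simeq\bdry\cS_s*X_s$ and $\cO_{s+1}\simeq\cO_s$.
\end{lemma}

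\begin{proof}
Let $p=(1,s+1)$ be the new mark. Call a vertex of $\cS_{s+1}$ {\it special} if its tree has a leaf carrying exactly two marks, namely $p$ and some $x\in X_s$. There is one special vertex for each $x$, and no two are adjacent. Let $\cS'$ be the subcomplex spanned by the other vertices. There is a simplicial map $\phi\colon\cS'\to\cS_s$ which forgets the orbit of $p$ and erases any resulting unmarked bivalent vertices with trivial stabilizer. A splitting is simple if and only if its image is.

A simplex mapping onto $T$ is obtained by placing $p$ at a vertex or at the midpoint of an edge of $T$. So the poset $\phi^{-1}(T)$ of these simplices is the face poset of the tree $T$, which is contractible. Let $P$ be any poset of non-empty simplices of $\cS_s$ and let $T\in P$. Each element of $\phi^{-1}(P_{\ge T})$ has a largest face mapping onto $T$, so this fiber deformation retracts to $\phi^{-1}(T)$. Hence $\phi^{-1}(P)\to P$ is a homotopy equivalence.

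Now $\cS_{s+1}$ is obtained from $\cS'$ by coning off the links of the special vertices, and $\phi$ maps each link isomorphically onto $\cS_s$. This gives the first equivalence. If $d\ge2$, adding or deleting a special vertex does not affect whether a splitting is simple. So the same argument gives the second equivalence, and deleting special vertices deformation retracts $\cO_{s+1}$ to $\phi^{-1}(\cO_s)\simeq\cO_s$.
\end{proof}

For free groups and $s=0$, parts (b) and (c) below are in \cite{Hat} and \cite{BG}.

\begin{proposition}\label{basic}
\begin{enumerate}
\item[(a)] If $d=0$, then $\cS_s$ is $(s-4)$-spherical. If $d=1$, then $\kappa(\cS_s)\ge s-1$.
\item[(b)] If $d\ge2$, then $\cS_s$ is contractible.
\item[(c)] If $d\ge2$, then $\bdry\cS_s\simeq FF(G,\cA)$ for $s\le1$, and $\kappa(\bdry\cS_s)\ge\kappa(FF(G,\cA))+s-1$ for $s\ge1$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $d=0$, then $\cS_s$ has dimension $s-4$ and $\cS_3$ is empty. If $d=1$, then $\cS_1$ is empty. So (a) follows from Lemma~\ref{marks}.

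For $(\Z,\emptyset)$ the complex $\cS_1$ is a single simple vertex. Together with Lemma~\ref{marks} and the theorem quoted above, this shows that every $\cO_s$ is contractible. If $d\ge2$, the fiber of the inclusion $\cO_s\to\cS_s$ over $T$ is the poset of simple refinements of $T$. This is $\prod_v\cO_{s_v}(G_v,\cA_v)$, which is contractible, so (b) follows.

Let $\cV(T)$ be the free factor system formed by the non-trivial vertex stabilizers of $T$. The map $\cV\colon\bdry\cS_0\to FF(G,\cA)$ reverses order, and its fiber over $\cB$ is $\cS_0(G,\cB)$. It is therefore a homotopy equivalence by (b). For $(\Z,\emptyset)$, both $\bdry\cS_1$ and $FF(G,\cA)$ are empty. Now (c) follows from Lemma~\ref{marks}.
\end{proof}

The {\it core} of a splitting $T$ is the face obtained by collapsing all edges of $T/G$ which are loops. The following lemma, needed in Section~\ref{systems}, is proved by the argument with purely separating sphere systems in \cite{HV}.

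\begin{lemma}\label{core}
Let $d\ge2$ and $k\ge1$. Suppose a subcomplex $Z\subset\cS_s$ contains all splittings with at most $k$ orbits of vertices, and contains any other splitting whenever it contains its core. Then $\kappa(Z)\ge N+k-1$.
\end{lemma}

\begin{proof}
We use induction on $\dim\cS_s$. Let $\sigma\notin Z$ be a splitting whose graph has no loops. Suppose this graph has $e$ edges and $r$ vertices, so that $r\ge k+1$. For each vertex $v$, let $Y(v)\subset\cS(v)$ consist of the splittings with one orbit of vertices. Then $\kappa(Y(v))\ge N_v$: this is vacuous if $N_v=0$, and otherwise it is the inductive hypothesis with $k=1$.

Let $\Lambda$ be the join of the $Y(v)$. The splittings with core $\sigma$ are the simplices of $\sigma*\Lambda$ which contain $\sigma$, and the other simplices of $\sigma*\Lambda$ have smaller cores. So $\cS_s$ is obtained from $Z$ by attaching the complexes $\sigma*\Lambda$ along $\bdry\sigma*\Lambda$, in order of increasing $e$. By \eqref{count},
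$$\kappa(\bdry\sigma*\Lambda)\ge(e-1)+N-(e-r+1)=N+r-2\ge N+k-1.$$
Since $\cS_s$ is contractible, Lemma~\ref{glue} finishes the proof.
\end{proof}

\section{The simplicial boundary}

This section contains the main step.

\begin{theorem}\label{boundary}
If $d=d(G,\cA)\ge2$, then $FF(G,\cA)$ is $(d-3)$-spherical.
\end{theorem}

We work with splittings which have a preferred vertex, the {\it root}. Its image in $T/G$ is also called the root, and valences are measured in $T/G$.

If $m\ge1$, put $A=A_1$ and $K=\cS=\cS_0$. The root is the vertex fixed by $A$.

If $m=0$, put $A=1$ and $\cS=\cS_1$. The root is the vertex carrying the mark $(1,1)$. Define $K$ in the same way as $\cS$, but allowing the root to be a leaf of $T$. Collapsing the edge at such a leaf gives a splitting in $\cS$ or the trivial splitting, and each of these arises exactly once. So $K$ is the cone on $\cS$.

In both cases $K$ is contractible, and $\bdry\cS\simeq FF(G,\cA)$. Let $L\subset K$ be the subcomplex of non-simple splittings. It equals $\bdry\cS$ if $m\ge1$, and it is the cone on $\bdry\cS$ if $m=0$. The {\it branches} of a simple splitting $T\in K$ are the closures of the components of the complement of the root in $T/G$. Let
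$$U=U(G,\cA)=L\cup\{\text{simple splittings with at least two branches}\}.$$

\begin{lemma}\label{branches}
$U$ is a subcomplex of $K$. It is obtained from $L$, and $U\cap\cS$ is obtained from $\bdry\cS$, in finitely many rounds of attaching contractible complexes along subcomplexes
$$E\simeq S^{c-2}*U(G_1,\cA_1)*\cdots*U(G_c,\cA_c),\qquad c\ge2,$$
where the complexities $d_i$ of the $(G_i,\cA_i)$ satisfy $2\le d_i<d$. If $m=0$, all the $\cA_i$ are empty. If $m\ge1$, they all contain $[A]$, and $\sum(d_i-1)=d-1$.
\end{lemma}

\begin{proof}
Let $T$ be simple with $c\ge2$ branches. Let $T_i$ be the component containing the root of the preimage of the $i$th branch, and let $G_i$ be the stabilizer of $T_i$. Then
$$G=G_1*_A\cdots*_AG_c.$$
The conjugates of the $A_l$ lying in $G_i$ form a free factor system $\cA_i$ of $G_i$, and $T_i$ is a simple rooted splitting of $(G_i,\cA_i)$ with one branch. Each branch contains a cycle or a non-root vertex with non-trivial group, so $d_i\ge2$. By \eqref{count} we have $\sum d_i=d$ if $m=0$, and $\sum(d_i-1)=d-1$ if $m\ge1$. In particular $d_i<d$. Call the set of subgroups $\{G_1,\dots,G_c\}$ the {\it type} of $T$.

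Fix a type, and let $K_i$ and $U_i$ be the complexes $K$ and $U$ for $(G_i,\cA_i)$. By induction on $d$, each $U_i$ is a subcomplex of $K_i$. Given rooted splittings $T_i'$ of the $(G_i,\cA_i)$, possibly trivial, we wedge their graphs of groups together at the roots, amalgamating the root groups over $A$. The result is a rooted splitting of $(G,\cA)$. Its tree is $\bigsqcup_iG\times_{G_i}T_i'$, with the $g$-translates of the $c$ roots identified for each $g\in G$. This construction commutes with collapsing edges, so it defines a simplicial map
$$J=K_1*\cdots*K_c\longrightarrow K$$
which preserves the dimensions of simplices. The image lies in $\cS$, because the root of a wedge has non-trivial group if some $T_i'$ is trivial, and has valence at least two otherwise.

By \eqref{count}, the wedge is simple if and only if every $T_i'$ is simple, and then its branches are the branches of all the $T_i'$. Let $E=\bigcup_iK_1*\cdots*U_i*\cdots*K_c$. A simplex of $E$ maps to a splitting which is non-simple or has more than $c$ branches. The simplices of $J$ outside $E$ are the tuples of simple one-branch splittings. They correspond bijectively to the simple splittings of the given type, the inverse being $T\mapsto(T_1,\dots,T_c)$.

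So the simple splittings with at least two branches can be added to $L$, or to $\bdry\cS$, in order of decreasing $c$, by attaching one copy of $J$ along $E$ for each type. The homotopy type of $E$ is given by \eqref{join}.
\end{proof}

\begin{corollary}\label{cut}
If $m=0$, then $U$ is contractible and $\bdry\cS\to U\cap\cS$ is a homotopy equivalence.
\end{corollary}

\begin{proof}
By induction on $d$, all the complexes $E$ in Lemma~\ref{branches} are contractible; for $d=2$ there are none. So $L\to U$ and $\bdry\cS\to U\cap\cS$ are homotopy equivalences, and $L$ is a cone.
\end{proof}

The second assertion is a rooted version of the removal of cut vertices by Conant, Gerlits and Vogtmann \cite{CGV} and by Br\"uck \cite{Br}.

\begin{proof}[Proof of Theorem~\ref{boundary}]
We show by induction on $d$ that
$$\kappa(\bdry\cS)\ge d-2\qquad\text{and}\qquad\kappa(U\cap\cS)\ge d-2.$$
For $d=2$ there is nothing to prove, and for $d=3$ we only need $FF(G,\cA)$ to be non-empty. So let $d\ge4$.

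The two inequalities are equivalent. For $m=0$ this is Corollary~\ref{cut}. For $m\ge1$ it follows from Lemma~\ref{glue}, since by induction the complexes $E$ of Lemma~\ref{branches} satisfy
$$\kappa(E)\ge c-1+\sum(d_i-2)=d-2.$$
We prove the second inequality by building $\cS$ from $U\cap\cS$.

Call $\sigma\in K$ a {\it fan} of valence $s$ if its root group is $A$ and its graph consists of $s$ edges joining the root to one other vertex $w$. By \eqref{count} we have $s\le N+1$ and
\begin{equation}\label{dw}
d_w=\begin{cases}d-2s+2&\text{if }m=0,\\ d-2s+1&\text{if }m\ge1.\end{cases}
\end{equation}
A splitting $T\in K$ outside $U$ is simple and has one branch. It has no loop at the root, since such a loop would be the whole graph, forcing $d\le3$. So collapsing all edges not incident to the root turns $T$ into a fan. The splittings outside $U$ which yield a given fan $\sigma$ are exactly those obtained by blowing up $w$ to a simple splitting. They are the simplices of $J_\sigma=\sigma*\cS(w)$ outside the subcomplex
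$$E_\sigma=\begin{cases}\bdry\sigma*\cS(w)&\text{if }d_w\le1,\\ \bigl(\bdry\sigma*\cS(w)\bigr)\cup\bigl(\sigma*\bdry\cS(w)\bigr)&\text{if }d_w\ge2.\end{cases}$$

Suppose a simplex of $E_\sigma$ is simple. It is then obtained from a simple splitting whose root has valence $s$ by collapsing one or more edges at the root. Each collapse merges the root with a vertex which has trivial group, and hence valence at least three, so each collapse raises the valence of the root. Thus every simplex of $E_\sigma$ lies in $U$ or has a root of valence greater than $s$. In particular,
\begin{equation}\label{top}
E_\sigma\subset U\quad\text{if }s=N+1.
\end{equation}
It follows that $\cS$ is obtained from $U\cap\cS$ by attaching the contractible complexes $J_\sigma$ along the $E_\sigma$, for all fans $\sigma\in\cS$, in order of decreasing valence.

If $m=0$, the fans in $\cS$ are those with $s\ge2$. So in all cases $d_w<d$ by \eqref{dw}. Since $\kappa(\bdry\sigma)=s-1$, Proposition~\ref{basic}, formula \eqref{join} and the inductive hypothesis give
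$$\kappa(E_\sigma)\ge\begin{cases}
1+(s-1)+(d_w-2+s-1)=d_w+2s-3&\text{if }d_w\ge2,\\
(s-1)+(s-1)=d_w+2s-3&\text{if }d_w=1,\\
(s-1)+(s-3)=d_w+2s-4&\text{if }d_w=0.
\end{cases}$$
If $m=0$, all three bounds are at least $d-2$ by \eqref{dw}. If $m\ge2$, then $d_w\ge1$ and the bound is $d-2$. In these cases we are done by Lemma~\ref{glue}, because $\cS$ is contractible.

Now let $m=1$, so that $U\cap\cS=U$. The bound is $d-2$ except when $d_w=0$, that is, when $s=N+1$. These fans are attached in the first round. If $U'$ is the result of that round, then $\kappa(U')\ge d-2$ by Lemma~\ref{glue}.

\begin{claim}
If $m=1$ and $\sigma$ is a fan of valence $N+1$, then $E_\sigma\to U$ is null-homotopic.
\end{claim}

To see this, choose a vertex $\tilde w$ of the tree $\sigma$ adjacent to the root $o$, and write its neighbors as $o,g_1o,\dots,g_No$. The $g_i$ freely generate a subgroup $B$ with $G=A*B$. The $B$-translates of the edges at $\tilde w$ form a fan $\sigma'$ of valence $N+1$ for $(B,\emptyset)$. Replacing the root group $R$ of a splitting of $B$ by $A*R$ defines a simplicial map $K(B,\emptyset)\to K(G,\cA)$. This map does not change quotient graphs, so it takes $U(B,\emptyset)$ into $U$. It takes $\sigma'$ to $\sigma$, and $E_{\sigma'}$ isomorphically onto $E_\sigma$. Since $N\ge2$, we may apply \eqref{top} to $\sigma'$. Hence $E_\sigma\to U$ factors through $U(B,\emptyset)$, which is contractible by Corollary~\ref{cut}. This proves the claim.

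By the claim, each of these inclusions $E_\sigma\to U$ extends over $J_\sigma$. So $U$ is a retract of $U'$, and $\kappa(U)\ge d-2$.
\end{proof}

\section{Free factor systems}\label{systems}

We now bound the number of factors. Let $n\ge2$, and let $P=P_n$ stand for either $PD_n$ or $FF_n$. In both cases $P_r$ is $(2r-3)$-spherical for all $r\ge1$. For $FF_r$ this is Theorem~\ref{boundary}. For $PD_r$ it is the main theorem of \cite{BMP}; see Theorem~1.1 and Section~1.2 there.

For $x\in P$, let $|x|$ be the number of factors and $r(x)$ the sum of their ranks. The function $2r(x)-|x|$ is strictly increasing on $P$. If the factors of $x$ have ranks $r_1,\dots,r_j$, then $P_{<x}$ is the proper part of a product, so $P_{<x}\simeq S^{j-2}*P_{r_1}*\cdots*P_{r_j}$. Therefore
\begin{equation}\label{lower}
\kappa(P_{<x})\ge2r(x)-|x|-1.
\end{equation}
For $y\ge x$, let $y_x\subseteq y$ consist of the factors of $y$ which contain a factor of $x$, up to conjugacy in the case of $FF_n$. The map $y\mapsto y_x$ preserves order and satisfies $x\le y_x\le y$. Its image is
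$$Q(x)=\{y\in P\mid y\ge x,\ y_x=y\}.$$

\begin{lemma}\label{upper}
If $|x|>k\ge1$, then $\kappa(P^k_{>x})\ge n-r(x)+k-1$.
\end{lemma}

\begin{proof}
Suppose first that $P=FF_n$. The map $y\mapsto y_x$ deformation retracts $P^k_{>x}$ to $Q(x)\cap P^k$. Let $Z\subset\cS_0(F_n,x)$ be the subcomplex of splittings in which the vertices fixed by the factors of $x$ lie in at most $k$ orbits. Collapsing loops does not affect this condition, so $\kappa(Z)\ge n-r(x)+k-1$ by Lemma~\ref{core}. The order-reversing map $Z\to Q(x)\cap P^k$ given by $T\mapsto\cV(T)_x$ has fiber $\cS_0(F_n,y)$ over $y$. It is a homotopy equivalence by Proposition~\ref{basic}(b).

Now suppose that $P=PD_n$. Given $y\in P^k_{>x}$, replace each factor of $y_x$ by the subgroup generated by the factors of $x$ which it contains. This deformation retracts $P^k_{>x}$ to the poset of partitions of the set $x$ into at most $k$ blocks, with the one-block partition omitted if $r(x)=n$. If $r(x)<n$, this poset has a greatest element. If $r(x)=n$, it consists of $k-1$ ranks of a partition lattice. It is then $(k-2)$-spherical, since rank-selected subposets of geometric lattices are shellable \cite{Bj}.
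\end{proof}

\begin{theorem}\label{spherical}
For $1\le k\le n$, the poset $P^k$ is homotopy equivalent to an $(n+k-3)$-spherical complex.
\end{theorem}

\begin{proof}
To find the connectivity, we build $P$ from $P^k$ by adding the elements with $|x|>k$ in order of increasing $2r(x)-|x|$. Adding $x$ cones off $P_{<x}*P^k_{>x}$. By \eqref{lower} and Lemma~\ref{upper},
$$\kappa(P_{<x}*P^k_{>x})\ge n+k-2+r(x)-|x|\ge n+k-2.$$
Since $\kappa(P)\ge2n-2\ge n+k-2$, Lemma~\ref{glue} shows that $P^k$ is $(n+k-4)$-connected.

To bound the dimension, we start from $P^0=\emptyset$ and build $P^j$ from $P^{j-1}$, for $j=1,\dots,k$, by adding the elements with $|x|=j$ in order of decreasing $r(x)$. Adding $x$ now cones off $P^{j-1}_{<x}*P^j_{>x}$.

Send $y\in P^{j-1}_{<x}$ to the set of factors of $x$ which contain a factor of $y$. This deformation retracts $P^{j-1}_{<x}$ to the poset of non-empty proper subsets of $x$, which is $S^{j-2}$.

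If $y\in P^j_{>x}$, then $y_x\ne x$, since otherwise $y$ would have more than $j$ factors. So $y\mapsto y_x$ deformation retracts $P^j_{>x}$ to $Q(x)-\{x\}$. Along a chain in $Q(x)$ the rank does not decrease, the number of factors does not increase, and at each step at least one of them changes. So $r(y)-|y|$ strictly increases. It is at least $1$ and at most $n-2$ on $Q(x)-\{x\}$, which therefore has dimension at most $n-3$.

Each cone is thus attached along a complex which deformation retracts to one of dimension at most $n+j-4$. Hence $P^k$ is homotopy equivalent to a complex of dimension at most $n+k-3$.
\end{proof}

This proves Theorem~\ref{main}, except for the non-triviality of the bouquets, which is shown in Section~\ref{apartments}.

\section{The Cohen--Macaulay property}

Following \cite{Qui}, we call a poset {\it Cohen--Macaulay} of dimension $q$ when it is $q$-spherical and each $p$-simplex has $(q-p-1)$-spherical link.

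\begin{proof}[Proof of Theorem~\ref{CM}]
Let $\cA\le\cB<\cC\le\{[G]\}$. Let $[C_1],\dots,[C_c]$ be the members of $\cC$ not in $\cB$, and put $d_i=d(C_i,\cB|C_i)\ge2$. By \eqref{interval}, the open interval $(\cB,\cC)$ has dimension $\sum(d_i-1)-2=d(G,\cB)-d(G,\cC)-2$, and it is homotopy equivalent to
$$S^{c-2}*FF(C_1,\cB|C_1)*\cdots*FF(C_c,\cB|C_c).$$
By Theorem~\ref{boundary} this join has $\kappa\ge c-1+\sum(d_i-2)=\sum(d_i-1)-1$, so the interval is spherical. The link of a $p$-simplex of $FF(G,\cA)$ is a join of $p+2$ consecutive intervals, so it is spherical of dimension
$$(d-1)-2(p+2)+(p+1)=(d-3)-p-1.$$
The statement about Outer space follows from Proposition~\ref{basic}(c).
\end{proof}

\section{Apartments}\label{apartments}

As in a building, non-trivial cycles can be found in finite subposets. A basis of $F_n$ supplies one for $k<n$, and a graph with two vertices and $n+1$ parallel edges supplies one for $k=n$. We keep the notation of Section~\ref{systems}.

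\begin{proposition}
$\widetilde H_{n+k-3}(P^k)\ne0$ for $1\le k\le n$.
\end{proposition}

\begin{proof}
Fix a basis $a_1,\dots,a_n$, and suppose first that $k<n$. Let $D\subset P$ be the subposet of elements whose factors are generated by disjoint subsets of the basis. For $x\in D$, the deformation retractions of $P^{j-1}_{<x}$ and $P^j_{>x}$ in the proof of Theorem~\ref{spherical} preserve $D$. The same filtration therefore shows that $H_i(P^k,D^k)=0$ for $i>n+k-3$. So it is enough to prove that $\widetilde H_{n+k-3}(D^k)\ne0$.

For $y\in D$, let $y^\flat$ be obtained by breaking each factor into the cyclic groups $\langle a_i\rangle$ which it contains. Let $x_0=\{\langle a_1\rangle,\dots,\langle a_n\rangle\}$. The inequalities $y\ge y^\flat\le x_0$ contract $D$. Build $D$ from $D^k$ in order of increasing $2r(x)-|x|$, so that adding $x$ cones off $D_{<x}*D^k_{>x}$. If $x\ne x^\flat$, the inequalities $y\ge y^\flat\le x^\flat$ contract $D_{<x}$. If $r(x)<n$, then $D^k_{>x}$ is contractible as in the second half of Lemma~\ref{upper}. Only $x_0$ remains, and hence
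$$\widetilde H_*(D^k)\cong\widetilde H_*(D_{<x_0}*D^k_{>x_0})=\widetilde H_*(S^{n-2}*\Pi),$$
where $\Pi$ is the $(k-2)$-dimensional poset of partitions of $\{1,\dots,n\}$ into at least $2$ and at most $k$ blocks. The partitions into intervals form a subdivided $(k-2)$-skeleton of an $(n-2)$-simplex. As $k<n$, this gives $\widetilde H_{k-2}(\Pi)\ne0$.

For $k=n$ we use the theorem that the simplicial complex of graphs on $\{0,\dots,n\}$ which are not $2$-connected is homotopy equivalent to a bouquet of $(n-1)!$ spheres of dimension $2n-3$ \cite{BBLSW}. A {\it block} of a graph is a maximal $2$-connected subgraph or a separating edge. Completing each block to a complete graph deformation retracts the face poset of this complex to the subposet $\Theta$ of graphs whose blocks are complete.

Put $a_0=1$, and for a block with vertex set $I$ let $F_I=\langle a_ia_j^{-1}\mid i,j\in I\rangle$. Spanning trees of the blocks extend to a tree on $\{0,\dots,n\}$, and the elements $a_ia_j^{-1}$ given by the edges of such a tree form a basis of $F_n$. So the groups $F_I$ form an element of $P$. The resulting map $\Theta\to P$ preserves order, and it is injective because $I$ can be read from the image of $F_I$ in $\Z^n$. Since $P$ has dimension $2n-3$, the group $H_{2n-3}(\Theta)\ne0$ injects into $H_{2n-3}(P)$.
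\end{proof}

\begin{remark}
The simplicial boundary of {\it reduced} Outer space, where separating edges are excluded, behaves differently. It maps to the Tits building of $\Q^n$ by sending a splitting to the span of its vertex groups in $H_1(F_n;\Q)$. The boundary of the simplex of a rose maps onto an apartment, so there is non-zero reduced homology in degree $n-2$. We do not determine the homotopy type of this space, which is also asked for in \cite{BG}.
\end{remark}

\section{The Steinberg module}

We finish by applying the filtration by valence of the root to $FC_n$ itself. It is closely related to the degree filtrations of Hatcher and Vogtmann \cite{Cerf} and of Aygun and Miller \cite{AM}. It is observed in \cite{BMP} that the latter yields partial resolutions of $\St_n$.

\begin{proof}[Proof of Theorem~\ref{steinberg}]
Let $\cS=\cS_1(F_n,\emptyset)$, and let $Z\subset\cS$ consist of the splittings with non-trivial root stabilizer. Taking this stabilizer gives an equivariant order-reversing map $Z\to FC_n$. Its fiber over $H$ is isomorphic to $\cS_0(F_n,\{[H]\})$, since $H$ determines the root. So it is a homotopy equivalence, and $H_*(\cS,Z)$ is $\St_n$ concentrated in degree $n-1$.

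Filter the chain complex $C_*(\cS,Z)$ by the valence $s$ of the root. Collapsing an edge at the root either raises $s$ or gives a splitting in $Z$, and other collapses preserve $s$. So the $s$th quotient of the filtration is
$$\bigoplus_\sigma C_*(\sigma*\Lambda_\sigma,\bdry\sigma*\Lambda_\sigma).$$
Here $\sigma$ runs over the splittings outside $Z$ in which the root has valence $s$ and meets every edge of the graph, and $\Lambda_\sigma$ is the join of the $\cS(w)$ over the non-root vertices $w$.

If some $G_w$ is non-trivial, the summand is acyclic by Proposition~\ref{basic}(b). Otherwise the graph of $\sigma$ has rank $n$ and is a wedge of $c$ pieces, where a piece of rank $l$ is a loop if $l=1$ and consists of $l+1$ parallel edges if $l\ge2$. Thus $s=n+c$. By Proposition~\ref{basic}(a), the homology $M_\sigma$ of the summand is free abelian of finite rank and lies in the top degree. A maximal blow-up of a piece of rank $l$ has $2l-1$ edges, so this degree is $2n-c-1$.

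The successive quotients therefore have homology in single, consecutive degrees, and these groups form a chain complex which computes $H_*(\cS,Z)$. Writing $R_i$ for the sum of the $M_\sigma$ with $c=n-i$, we obtain an exact sequence of $\Aut(F_n)$-modules
$$0\to R_{n-1}\to\cdots\to R_1\to R_0\to\St_n\to0.$$
The $\sigma$ which occur are marked graphs of rank $n$ with a basepoint. They fall into finitely many orbits, and the stabilizer $W_\sigma$ of $\sigma$ is the finite group of automorphisms of the based graph. So each $R_i$ is finitely generated and free over any torsion-free subgroup $\Gamma$ of finite index.

By \cite{BF}, such a $\Gamma$ is a duality group of dimension $2n-2$. Its dualizing module $\mathbb D$ therefore satisfies $H_{2n-2}(\Gamma;\mathbb D)\cong H^0(\Gamma;\Z)=\Z$. But $H_{2n-2}(\Gamma;\St_n)=0$, since $2n-2>n-1$. Hence $\St_n$ is not isomorphic to $\mathbb D$, even after tensoring with $\Q$.

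Finally, each $R_i\otimes\Q$ is projective over $\Q[\Aut(F_n)]$, so for the last assertion it suffices to show that $M_\sigma\otimes\Q$ has no $W_\sigma$-coinvariants. Since $W_\sigma$ is finite, this module is a direct summand of the top rational chain group of $\sigma*\Lambda_\sigma$. The graph of a top-dimensional simplex is either a rose or has two parallel edges at the root, because a leaf of a blown-up tree carries two marks. Interchanging two petals, or the two parallel edges, gives an element of $W_\sigma$ which reverses the orientation of the simplex. So the coinvariants vanish.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} J. Aygun and J. Miller, {\it A degree theorem for the simplicial closure of Auter space}, Homology Homotopy Appl. 26 (2024).

\bibitem{BBLSW} E. Babson, A. Bj\"orner, S. Linusson, J. Shareshian and V. Welker, {\it Complexes of not $i$-connected graphs}, Topology 38 (1999), 271--299.

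\bibitem{BF} M. Bestvina and M. Feighn, {\it The topology at infinity of $\Out(F_n)$}, Invent. Math. 140 (2000), 651--692.

\bibitem{Bj} A. Bj\"orner, {\it Shellable and Cohen--Macaulay partially ordered sets}, Trans. Amer. Math. Soc. 260 (1980), 159--183.

\bibitem{Br} B. Br\"uck, {\it Bond thickenings of the simplicial boundary of Outer space}, arXiv:2608.04456.

\bibitem{BG} B. Br\"uck and R. Gupta, {\it Homotopy type of the complex of free factors of a free group}, Proc. London Math. Soc. 121 (2020), 1737--1765.

\bibitem{BMP} B. Br\"uck, J. Miller and K. I. Piterman, {\it An analogue of Rognes' connectivity conjecture for free groups}, arXiv:2512.19128.

\bibitem{BP} B. Br\"uck and K. I. Piterman, {\it Connectivity of partial basis complexes of freely decomposable groups}, arXiv:2410.17121.

\bibitem{CGV} J. Conant, F. Gerlits and K. Vogtmann, {\it Cut vertices in commutative graphs}, Quart. J. Math. 56 (2005), 321--336.

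\bibitem{CV} M. Culler and K. Vogtmann, {\it Moduli of graphs and automorphisms of free groups}, Invent. Math. 84 (1986), 91--119.

\bibitem{GL} V. Guirardel and G. Levitt, {\it The outer space of a free product}, Proc. London Math. Soc. 94 (2007), 695--714.

\bibitem{HM} M. Handel and L. Mosher, {\it Relative free splitting and free factor complexes I: Hyperbolicity}, arXiv:1407.3508.

\bibitem{Hat} A. Hatcher, {\it Homological stability for automorphism groups of free groups}, Comment. Math. Helv. 70 (1995), 39--62.

\bibitem{Cerf} A. Hatcher and K. Vogtmann, {\it Cerf theory for graphs}, J. London Math. Soc. 58 (1998), 633--655.

\bibitem{HV} A. Hatcher and K. Vogtmann, {\it The complex of free factors of a free group}, Quart. J. Math. 49 (1998), 459--468; corrected version, arXiv, March 2022.

\bibitem{HMNP} Z. Himes, J. Miller, S. Nariman and A. Putman, {\it The free factor complex and the dualizing module for the automorphism group of a free group}, arXiv:2203.03102.

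\bibitem{PW} D. Petersen and R. D. Wade, {\it The handlebody group is a virtual duality group}, preprint, 2024.

\bibitem{Qui} D. Quillen, {\it Homotopy properties of the poset of nontrivial $p$-subgroups of a group}, Adv. Math. 28 (1978), 101--128.

\bibitem{Wal} J. W. Walker, {\it Canonical homeomorphisms of posets}, European J. Combin. 9 (1988), 97--107.

\bibitem{Wil} T. Willwacher, {\it M. Kontsevich's graph complex and the Grothendieck--Teichm\"uller Lie algebra}, Invent. Math. 200 (2015), 671--760.

\end{thebibliography}

\end{document}
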